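\documentclass[letterpaper,leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\advance\textwidth by 2.5cm
\advance\oddsidemargin by -1.4cm \advance\evensidemargin by -1.4cm
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\X}{\mathcal X}\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}\newcommand{\RR}{\mathcal R}\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}\newcommand{\vt}{\vartheta}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A phase transition for Navier-Stokes equations]{A phase transition for stochastic damped Navier-Stokes equations in $\mathbb R^2$}
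\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped Navier-Stokes equations in $\R^2$ with an additive Gaussian noise which is white in time and homogeneous in space. We prove global well-posedness and the existence of an invariant measure. This measure is unique when the deterministic force and the noise are weak. Our main result is that uniqueness fails in general, even though the noise is non-degenerate: for a suitable smooth force, periodic in space and time, there are at least two invariant measures at every sufficiently small noise intensity.
\end{abstract}
\maketitle

\section{Introduction}
We study a viscous incompressible fluid which fills the plane, is slowed down by linear friction, and is stirred everywhere. Its velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{ini}
\begin{cases}
dv+[-\nu\Delta v+\gamma v+(v\cdot\nabla)v+\nabla p]\,dt=f\,dt+\eps\,dW,\\
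\dv v=0,
\end{cases}
\end{equation}
where $\nu,\gamma>0$. After rescaling time and space we take $\nu=\gamma=1$. The force $f$ is deterministic. The Wiener process $W$ is smooth in space and its law is translation invariant. It does not decay at infinity, so one has to work with unbounded velocity fields of infinite energy.

On a torus or a bounded domain, a sufficiently non-degenerate noise makes the invariant measure unique at every viscosity \cite{FM,HM,KS}. This remains true when $f$ is periodic in time \cite{DD}. In the plane, Brze\'zniak and Ferrario \cite{BF} constructed an invariant measure on the space of finite energy fields, for a rough multiplicative noise which decays at infinity. Uniqueness in the plane is one of the open problems listed by Kuksin and Shirikyan \cite{KS}. Nersesyan and Zhao \cite{NZ} proved it for additive noise which decays at infinity; see \cite{Zh} for non-decaying initial data. Homogeneous random fields are the usual setting of the statistical theory of turbulence \cite{VF}. For homogeneous noise there are weak solutions in three dimensions \cite{Ba} and an ergodic theory of the Burgers equation \cite{DGR}, but we know of no result on uniqueness or non-uniqueness of invariant measures for \eqref{ini}.

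We show that in this setting the answer depends on the force. First, equation \eqref{ini} defines a Markov process and has an invariant measure, with no restriction on the size of the forcing (Theorem \ref{th:exist}). Second, when $f$ and $\eps$ are small, all solutions approach each other exponentially fast and the invariant measure is unique (Theorem \ref{th:uniq}). Third, there is a smooth force, periodic in space and time, for which the fluid remembers its initial state for ever and has at least two invariant measures, for all small $\eps>0$ (Theorem \ref{th:main}).

Thus the uniqueness theory of the two dimensional stochastic Navier-Stokes equations does not extend to infinite volume. The examples of non-uniqueness for finite dimensional fluid models in \cite{BKP,HS} rely on a degenerate noise. Here the noise acts in every direction, and because of the damping the two measures cannot be explained by a conserved mean velocity. The force in our example is specially constructed and depends on time. We do not know whether a time-independent force, or a strong noise alone, can have the same effect.

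The mechanism is the following. The force switches unstable vortices on and off at points which are far apart. Each vortex amplifies the weak uniform flow in which it finds itself, and through the pressure it produces a new weak flow at the other points. We prove that every bounded solution defined in the infinite past behaves, in the limit of large separation, like a neural network, and that the network can be made to run an error-correcting cellular automaton. The noise produces faults of unbounded size and range. We show that they are sparse enough to be corrected.

Several ideas come from earlier work. Weighted energy estimates at a large scale were used for the deterministic damped equation by Zelik \cite{Ze}; see also \cite{CK} for unbounded flows. The uniqueness proofs use Yudovich's argument \cite{Yu} and time-dependent weights as in \cite{HL}. The unstable vortex is due to Vishik \cite{Vi} and to Albritton, Bru\'e and Colombo \cite{ABC}. The approximation argument for networks is that of \cite{LLPS}. The automaton is an eroder in the sense of Toom \cite{To}, of the kind called a squeezing code in \cite{LR}, and our multiscale argument is a variant of those of G\'acs \cite{Ga} and Bramson and Gray \cite{BG}. Simulating Toom's rule by periodically driven Langevin dynamics was proposed, with numerical evidence, in \cite{MZYZ}. For computation by fluids without noise see \cite{CMPP}.

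The paper is organized as follows. Section 2 contains the spaces, the assumptions and the definitions. In Section 3 we construct the solutions and the invariant measures. Section 4 deals with weak forcing, and Section 5 with non-uniqueness.

\section{Mathematical framework}
\subsection{Spaces and operators}
We identify $\R^2$ with $\C$. Products, powers and conjugates of vectors are the complex ones, and $v\cdot w$ is the scalar product. We write $\omega=\curl v$, $v\odot w=v\otimes w+w\otimes v$, $\jb x=(1+|x|^2)^{1/2}$ and $\ell(x)=\log(e+|x|)$. The disc with centre $x$ and radius $r$ is $D(x,r)$. The space of divergence free fields in $L^2$ is $H$, and $\Pi$ is the Leray projection. The letters $c,C$ denote positive constants whose values may change.

For a test field $\zeta$ we have $|\nabla\Pi\zeta|\le C\jb x^{-3}$. Hence $\Pi\dv F$ is defined by duality for every symmetric matrix field $F$ with $\jb x^{-3}F\in L^1$. We put $\nabla p[F]=\Pi\dv F-\dv F$. Let $S(t)=e^{t(\Delta-1)}$ and let $K_t$ be the kernel of $S(t)\Pi\dv$. The classical bounds on the Oseen kernel give, for $V\in\C$,
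\begin{equation}\label{oseen}
|K_t(x)|\le \frac{Ce^{-t}}{(\sqrt t+|x|)^{3}},\qquad
\Big|K_t(x)(V\otimes V)+\frac{e^{-t}}\pi\,\overline{V^2/x^3}\Big|\le \frac{Cte^{-t}|V|^2}{|x|^{5}}.
\end{equation}
Indeed, the point stress $(V\otimes V)\delta_0$ has pressure $\re(V^2/x^2)/2\pi$, which is harmonic away from the origin. We denote the space-time convolution by $K*F$.

For $r\ge1$ and $y\in\R^2$ we set
\[
\rho_r(x)=(r^2+|x|^2)^{1/2},\quad \varphi_{r,y}(x)=\frac{r^{1/2}}{\rho_r(x-y)^{3}},\quad
Z_{r,y}(v)=\int\varphi_{r,y}\,(|v|^2+\omega^4)\,dx .
\]
Note that $\int\varphi_{r,y}=2\pi r^{-1/2}$ and, for $r\le r'$,
\begin{equation}\label{compare}
Z_{r,y}\le (r'/r)^{5/2}Z_{r',y},\qquad Z_{r,y'}\le(1+|y-y'|/r)^3Z_{r,y}.
\end{equation}
The state space is $\X=\bigcup_{N\ge1}\K_N$, where
\[
\K_N=\{v:\ \dv v=0,\ Z_{r,y}(v)\le N\text{ for all }y\in\R^2\text{ and }r\ge\ell(y)\}.
\]
It contains all bounded divergence free fields with bounded vorticity. We give it the topology of locally uniform convergence.

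\begin{lemma}\label{le:point}
If $\dv v=0$ and $Z_{r,y}(v)\le\vt$, then
\[
|v(x)|\le c_\vt\, r^{-1/6}\rho_r(x-y),\qquad \|\nabla v\|_{L^4(D(y,r))}^{4/3}\le c_\vt\, r^{5/6},
\]
where $c_\vt$ is non-decreasing in $\vt$ and tends to $0$ as $\vt\to0$.
\end{lemma}
\begin{proof}
Let $\rho=\rho_r(x-y)$ and $A=\rho^3r^{-1/2}$. Then $\int_{D(x,\rho)}(|v|^2+\omega^4)\le8\vt A$. By the Cauchy-Pompeiu formula and H\"older's inequality,
\[
|v(x)|\le Cd^{-1}\|v\|_{L^2(D(x,d))}+Cd^{1/2}\|\omega\|_{L^4(D(x,d))}.
\]
The choice $d=A^{1/6}\le\rho$ gives the first bound. The second follows from the elliptic estimate $\|\nabla v\|_{L^4(D(y,r))}\le C\|\omega\|_{L^4(D(y,2r))}+Cr^{-3/2}\|v\|_{L^2(D(y,2r))}$.
\end{proof}

In particular $|v(x)|\le C_N\ell(x)$ on $\K_N$. Since $Z_{r,y}$ is lower semicontinuous, the lemma also shows that $\K_N$ is compact.

\begin{lemma}\label{le:press}
Let $\alpha\in[5/2,3]$, $\rho=\rho_r$, and let $w\in H^1_{\rm loc}$ be divergence free. Then
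\[
\Big|\int\rho^{-\alpha}w\cdot\nabla p[F]\Big|\le C\|\rho^{-\alpha/2}w\|_{L^2}
\big(\|\rho^{-\alpha/2-1}F\|_{L^2}+r^{1-\alpha/2}\|\rho^{-3}F\|_{L^1}\big).
\]
\end{lemma}
\begin{proof}
Let $r_j=2^jr$, $j\ge0$. Take a partition of unity $\eta_j$, supported in $\{r_j/2\le\rho\le2r_j\}$, with $|\nabla\eta_j|\le C/r_j$; the integral is understood as the sum of its dyadic pieces. In the $j$-th piece we split $F$ at $|x|=8r_j$. For the inner part we integrate by parts and use the $L^2$ bound for the Riesz transforms. This gives
\[
C\,r_j^{-\alpha/2}\|w\|_{L^2(\operatorname{supp}\eta_j)}\ r_j^{-\alpha/2-1}\|F\|_{L^2(D(0,8r_j))},
\]
which we sum by the Cauchy-Schwarz inequality. The pressure gradient of the outer part is at most $C\|\rho^{-3}F\|_{L^1}$ on $\operatorname{supp}\eta_j$, and $\int\rho^{-\alpha}|w|\le Cr^{1-\alpha/2}\|\rho^{-\alpha/2}w\|_{L^2}$.
\end{proof}

\subsection{Abstract formulation}
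We write \eqref{ini} as
\begin{equation}\label{sns}
dv+[-\Delta v+v+\Pi\dv(v\otimes v)]\,dt=f\,dt+\eps\,dW .
\end{equation}
Throughout the paper we assume the following.
\begin{enumerate}
\item[{\bf (F)}] The force $f(t,x)$ is smooth and divergence free, and $\|f\|:=\sup_{t,x}(|f|+|\nabla f|)$ is finite.
\item[{\bf (W)}] $\eps\in[0,1]$ and $W=\chi*\mathcal W$, where $\chi\in C_c^\infty(\R^2;\R^2)$ is divergence free and $\mathcal W$ is a cylindrical Wiener process on $L^2(\R^2)$ with filtration $\{\mathbb F_t\}$.
\end{enumerate}
The size of $\chi$ is arbitrary. If $\chi\ne0$, its Fourier transform is non-zero almost everywhere. The noise is then \emph{non-degenerate}: $\int W(1)\cdot\zeta$ has positive variance for every $\zeta\in H\setminus\{0\}$.

Let $\square$ range over the unit squares of the integer grid. Since $\chi$ has compact support, a martingale with $dM=\jb{J,dW}+\jb{J',\curl dW}$ satisfies
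\begin{equation}\label{qv}
\frac{d\jb M}{dt}\le C\sum_\square\Big(\int_\square|J|+|J'|\Big)^2 .
\end{equation}

\begin{definition}
A solution is an adapted process with continuous paths in $\X$ which satisfies \eqref{sns} in the sense of distributions and which, almost surely, stays in some $\K_N$ on each bounded time interval.
\end{definition}

The a priori estimates will be proved for the larger class of \emph{tempered} solutions. These are the adapted continuous fields which satisfy \eqref{sns} and for which $\sup_{r\ge1}Z_{r,0}(v(t))$ is locally bounded in $t$. Interior parabolic regularity, applied to $\omega-\eps\curl W$, shows that a tempered solution is smooth in $x$ after the initial time and that $\omega$ is continuous in time with values in $L^4_{\rm loc}$. Moreover $\int_{D(0,R)}(|v|^2+\omega^4)=O(R^{5/2})$. Hence $Z_{r,y}(v(t))$ is continuous. It\^o's formula for it is obtained by inserting a cut-off at radius $R$ and letting $R\to\infty$, with the help of Lemmas \ref{le:point} and \ref{le:press}.

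\subsection{Invariant measures}
Given existence and uniqueness, we put $P_t\phi(v_0)=\EE\,\phi(v(t))$, where $v(0)=v_0$. If $f$ does not depend on time, a Borel probability measure $\mu$ on $\X$ is \emph{invariant} when $P_t^*\mu=\mu$ for all $t\ge0$. If $f$ has period $\mathsf T$ in time, then $v(k\mathsf T)$, $k\ge0$, is a homogeneous Markov chain, and $\mu$ is \emph{invariant} when $P_{\mathsf T}^*\mu=\mu$.

\section{Invariant measures for arbitrary forcing}
\begin{theorem}\label{th:exist}
For every $v_0\in\X$, equation \eqref{sns} has a pathwise unique solution with $v(0)=v_0$, and these solutions form a Markov process. For all $N$ and $\delta>0$ there is $N'$ such that
\begin{equation}\label{tight}
\PP\big(v(t)\in\K_{N'}\text{ for all }t\in[n,n+1]\big)\ge1-\delta,\qquad v_0\in\K_N,\ n=0,1,\dots
\end{equation}
If $f$ is independent of time, respectively $\mathsf T$-periodic, then the time averages of the laws of $v(t)$, respectively of $v(k\mathsf T)$, are tight, and their limit points are invariant measures.
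\end{theorem}

For $f=0$ and $v_0=0$ these measures are translation invariant. We first prove the two estimates on which the theorem rests.

\subsection{Boundedness in probability}
Let $a=e^{1/3}$ and $\RR=\{a^j:j\ge0\}$. Fix a level $\vt>0$ and a tempered solution $v$. For an integer $n$, $r\in\RR$ and $y\in\R^2$, we consider on $[n,n+1]$ the shrinking weight $\varphi=\varphi_{r(s),y}$, where $r(s)=ra^{n+1-s}$. We put $Z(s)=Z_{r(s),y}(v(s))$ and
\[
M_{n,r,y}(t)=\eps\int_n^t1_{\{Z\le2\vt\}}\big(2\jb{\varphi v,dW}+4\jb{\varphi\omega^3,\curl dW}\big).
\]

We apply It\^o's formula to $Z$, using the equations for $v$ and $\omega$, on the set $\{Z\le2\vt\}$. The damping contributes at most $-2Z$, and $\partial_s\varphi\le\frac56\varphi$. The viscous terms contribute at most $Cr^{-2}Z$. By Lemma \ref{le:point}, $|v\cdot\nabla\varphi|\le C_\vt r^{-1/6}\varphi$. By Lemma \ref{le:press} with $\alpha=3$, the pressure term is at most $C_\vt r^{-1/6}Z$. The force and the It\^o corrections are estimated by H\"older's inequality and $\int\varphi\le2\pi r^{-1/2}$. Altogether,
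\[
dZ\le\big(-\tfrac76Z+C_\vt r^{-1/6}Z+C_\vt(\|f\|+\eps^2\|\chi\|_{H^1}^2)\,r^{-1/8}\big)ds+dM_{n,r,y},
\]
where $C_\vt$ depends only on $\vt$ and is non-decreasing. We fix $r_*\in\RR$ with
\begin{equation}\label{rstar}
C_\vt r_*^{-1/6}\le\tfrac16,\qquad C_\vt(\|f\|+\eps^2\|\chi\|_{H^1}^2)\,r_*^{-1/8}\le\tfrac\vt{20}.
\end{equation}
Let $\xi_n(y)$ be the least $R\in\RR$, $R\ge r_*$, such that $\sup_{[n,n+1]}|M_{n,r,y}|\le\vt/40$ for all $r\in\RR$ with $r\ge R$.

\begin{lemma}\label{le:step}
Let $R_0(y)\in\RR$ be such that $Z_{r,y}(v(0))\le\vt$ for all $r\in\RR$, $r\ge R_0(y)$. Define
\begin{equation}\label{Rn}
R_{n+1}(y)=\max\Big(a^{-n-1}R_0(y),\ \max_{0\le k\le n}a^{k-n}\xi_k(y)\Big).
\end{equation}
Then, for $r\in\RR$ with $r\ge R_{n+1}(y)$,
\begin{equation}\label{step}
Z_{r,y}(v(n+1))\le\vt/2,\qquad \sup_{n\le s\le n+1}Z_{r,y}(v(s))\le3\vt .
\end{equation}
Moreover, with constants depending only on $\vt$ and $\chi$,
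\begin{equation}\label{tail}
\PP\big(\xi_n(y)>R\,\big|\,\mathbb F_n\big)\le C\exp(-cR^{5/4}/\eps^2),\qquad R\ge r_* .
\end{equation}
\end{lemma}
\begin{proof}
We have $R_{n+1}=\max(R_n/a,\xi_n)$. So $ar\ge R_n(y)$ and, by induction, $Z(n)\le\vt$. As long as $Z\le2\vt$ we have $dZ\le(-Z+\vt/20)ds+dM_{n,r,y}$. Integrating by parts in the stochastic integral, we get
\[
Z(s)\le e^{n-s}\vt+\vt/20+2\sup|M_{n,r,y}|\le(e^{n-s}+\tfrac1{10})\vt .
\]
Hence $Z$ does not reach $2\vt$, and \eqref{step} follows from \eqref{compare}.

Put $\varphi_\square=\sup_\square\varphi\le r^{-5/2}$ and $Z_\square=\int_\square\varphi(|v|^2+\omega^4)$. On $\{Z\le2\vt\}$, H\"older's inequality gives
\begin{equation}\label{cube}
\int_\square\varphi\,(|v|+|\omega|^3)\le C\varphi_\square^{1/4}Z_\square^{1/2},\qquad\sum_\square Z_\square\le2\vt .
\end{equation}
By \eqref{qv}, the quadratic variation of $M_{n,r,y}$ is at most $C\eps^2r^{-5/4}$. The exponential martingale inequality, summed over $r>R/a$ in $\RR$, gives \eqref{tail}.
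\end{proof}

For $v_0\in\K_N$ we take $\vt=N$ and $R_0(y)\le a\ell(y)$. By \eqref{Rn} and \eqref{tail},
\begin{equation}\label{BC}
\lim_{A\to\infty}\ \sup_n\sum_{y\in\Z^2}\PP\big(R_{n+1}(y)>A\ell(y)\big)=0 .
\end{equation}
Together with \eqref{step} and \eqref{compare}, this proves \eqref{tight} for every tempered solution.

\subsection{Pathwise uniqueness and existence}
Let $\psi_y(x)=\jb{(x-y)/r_1}^{-1}$, where $r_1$ is a large absolute constant.

\begin{lemma}\label{le:diff}
Let $v,\tilde v$ be two solutions with the same $f$ and $W$, and let $w=v-\tilde v$. Put
\[
G(x)=|v(x)|+|\tilde v(x)|+\|\nabla v\|_{L^4(D(x,2))}^{4/3},\qquad\Theta_y=\sup_xG(x)\jb{x-y}^{-1/4}.
\]
There is an absolute constant $C_1$ such that, for every $C^1$ function $\alpha(s)\in[5/2,3]$,
\[
\frac d{ds}\int\psi_y^\alpha|w|^2\le\int\Big(-\frac32+C_1G+C_1\Theta_y+\alpha'\log\psi_y\Big)\psi_y^\alpha|w|^2 .
\]
\end{lemma}
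\begin{proof}
With $F=v\otimes v-\tilde v\otimes\tilde v$ we have $|F|\le CG|w|$ and
\[
\partial_s|w|^2=\Delta|w|^2-2|\nabla w|^2-2|w|^2-\tilde v\cdot\nabla|w|^2-2(w\cdot\nabla v)\cdot w-2w\cdot\nabla p[F].
\]
For $r_1$ large, $\Delta\psi_y^\alpha\le\psi_y^\alpha/4$. The transport term contributes at most $C\Theta_y\int\psi_y^\alpha|w|^2$. So does the pressure, by Lemma \ref{le:press}, because $\jb x^{\alpha/2-3+1/4}\in L^2$. On a unit disc, the Gagliardo-Nirenberg inequality gives, for every $\eta>0$,
\[
\int|\nabla v||w|^2\le C\|\nabla v\|_{L^4}\|w\|_{L^2}^{3/2}\|w\|_{H^1}^{1/2}\le\eta\|w\|_{H^1}^2+C_\eta\|\nabla v\|_{L^4}^{4/3}\|w\|_{L^2}^2 .
\]
We integrate this over the centre of the disc against $\psi_y^\alpha$ and take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Suppose that $v$ and $\tilde v$ stay in $\K_N$ on $[0,T]$, so that $G\le C\ell$. Let $\mathcal E=\int\psi_0^3|w|^2$. Splitting the integral in Lemma \ref{le:diff} at $|x|=A\ge1$, we get $\mathcal E'\le C\log(e+A)\,\mathcal E+CA^{-1/2}$. Hence $\mathcal E'\le C\mathcal E\log(3+1/\mathcal E)$. Osgood's lemma gives pathwise uniqueness, and continuous dependence on the initial datum with a modulus depending only on $N$ and $T$.

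For existence, let $\eta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take the stream functions of $v_0$ and $f$ which vanish at the origin, multiply them by $\eta(\ell(x)/k)$, and mollify the initial datum. The gradient of the cut-off is $O(\jb x^{-1}\ell(x)^{-1})$. Hence the new initial data lie in a fixed $\K_N$ and the new forces have bounded norms $\|\cdot\|$. Replace $W$ by $\chi*(1_{D(0,k)}\mathcal W)$. The classical finite energy theory gives global solutions $v^k$, smooth in $x$, and the proof of \eqref{tight} applies to them uniformly in $k$.

By Fatou's lemma, for almost every path and every $T$ some subsequence of $v^k$ stays in one $\K_{N'}$ on $[0,T]$. This set is compact and the equation gives equicontinuity in time, so a further subsequence converges to a solution for that path. The same compactness argument shows that the pairs $(v_0,W|_{[0,T]})$ which admit a solution in $\K_{N'}$ form a closed set, on which the solution map is continuous by uniqueness. Thus $v(T)$ is a Borel function of $(v_0,W|_{[0,T]})$. In particular $v$ is adapted, and the Markov property follows from uniqueness and the independence of the increments of $W$.

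Let $\phi$ be bounded and continuous. By \eqref{tight} and continuous dependence, $P_t\phi$ is continuous on each $\K_N$. By \eqref{tight} again, the time averages $\mu_n$ satisfy $\inf_n\mu_n(\K_N)\to1$ as $N\to\infty$. If $\mu_n\to\mu$ along a subsequence, Tietze's extension theorem therefore gives $\int P_t\phi\,d\mu_n\to\int P_t\phi\,d\mu$. The Krylov-Bogoliubov argument now shows that $\mu$ is invariant.
\end{proof}

\section{Uniqueness for weak forcing}
\begin{theorem}\label{th:uniq}
There is $\eps_0=\eps_0(\chi)>0$ such that, if $\|f\|+\eps\le\eps_0$, any two solutions $v,\tilde v$ of \eqref{sns} satisfy
\[
\lim_{t\to\infty}e^{t/2}\int\jb x^{-3}|v(t)-\tilde v(t)|^2dx=0\qquad\PP\text{-a.s.}
\]
If moreover $f$ is constant or periodic in time, the invariant measure is unique, and the law of $v(t)$, respectively of $v(k\mathsf T)$, converges to it for every $v_0\in\X$.
\end{theorem}
\begin{proof}
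Let $b\in(0,1/4)$ be a small number, fixed at the end; the constants $C$ do not depend on it. By Lemma \ref{le:point} we can choose $\vt\le1/2$ with the following property: if $Z_{r,y}\le3\vt$ for both solutions and $r\ge4$, then $C_1G\le br$ on $D(y,1)$. Take $r_*\ge4$ satisfying the first condition in \eqref{rstar} at level $1/2$, hence at level $\vt$. Take $\eps_0$ so small that the second condition holds and, by \eqref{tail}, that $\EE[e^{3\xi_n(y)}|\mathbb F_n]\le2e^{3r_*}$.

By \eqref{step} and \eqref{BC}, each unit of time halves the level, for $y\in\Z^2$ and radii above a finite random multiple of $\ell(y)$. Conditioning on finitely many initial steps, we may therefore assume that Lemma \ref{le:step} applies to both solutions at level $\vt$, with $R_0(y)\le a^{n_0}\ell(y)$ for all $y\in\Z^2$ and some integer $n_0$. We now let $\xi_n$ and $R_n$ denote the maxima of these quantities over the two solutions, and put
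\[
H_n(y)=\sup_{x\in\Z^2}\big(R_{n+1}(x)-\log\jb{x-y}\big),\qquad
\Xi_k(y)=\sup_{x\in\Z^2}\big(\xi_k(x)-\log\jb{x-y}\big).
\]
Both are at least $1$. Since $\sum_x\jb x^{-3}<\infty$, we have $\EE[e^{3\Xi_k(y)}|\mathbb F_k]\le C$. By \eqref{Rn},
\begin{equation}\label{Hn}
H_n(y)\le Ca^{n_0-n}\ell(y)+\sum_{k=0}^na^{k-n}\,\Xi_k(y),\qquad n\ge n_0 .
\end{equation}

Let $t\in[n,n+1]$ and $\mathcal E_t(y)=\int\psi_y^3|w(t)|^2$. We use Lemma \ref{le:diff} on $[n,t]$ with $\alpha(s)=3-b(t-s)$. By the choice of $\vt$,
\[
C_1G+C_1\Theta_y+b\log\psi_y\le CbH_n(y).
\]
Also $\psi_y^{3-b}\le\psi_y^3+Cb\psi_y^{5/2}$. With $J(y)=1_{\{y=0\}}+Cb\jb y^{-5/2}$, it follows that
\begin{equation}\label{iter}
\mathcal E_t(y)\le e^{-\frac32(t-n)+CbH_n(y)}\sum_{y'\in\Z^2}J(y-y')\,\mathcal E_n(y').
\end{equation}
We iterate \eqref{iter} down to time $n_0$, where $\mathcal E_{n_0}(y)\le CR_{n_0+1}(y)^{5/2}\le C_be^{bH_{n_0}(y)}$. This gives a sum over deterministic lattice paths $y_{n_0},\dots,y_{n+1}=0$.

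Along such a path, the first terms in \eqref{Hn} add up to at most $C+C\sum_j\log\jb{y_{j+1}-y_j}$. For each $k$, the variables $\Xi_k(y_j)$ occur with total weight at most $C$. By Jensen's inequality and successive conditioning, they contribute at most $e^{Cb(n+1)}$ to the expectation. Therefore
\[
\EE\sup_{n\le t\le n+1}\mathcal E_t(0)\le C_be^{Cbn}\Big(e^{-3/2}\sum_yJ(y)\jb y^{Cb}\Big)^{n-n_0}\le C_{b,n_0}\,e^{-n}
\]
if $b$ is small. The Borel-Cantelli lemma gives the first claim. By \eqref{tight}, $v(t)-\tilde v(t)\to0$ locally uniformly in probability, and the second claim follows.
\end{proof}

\section{Non-uniqueness for a periodic force}
\begin{theorem}\label{th:main}
There exist a force $f$ satisfying {\bf (F)}, periodic in both space variables and $\mathsf T$-periodic in time, two initial data $v_0^\pm\in\X$ and a number $\kappa>0$ with the following property. For every $\chi$ as in {\bf (W)} and every $\delta\in(0,1/2)$ there is $\eps_1>0$ such that, for $0<\eps\le\eps_1$, the corresponding solutions satisfy
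\[
\PP\big(\pm v_1^\pm(k\mathsf T,0)\ge\kappa\big)\ge1-\delta\qquad\text{for all }k\ge1,
\]
where $v_1$ is the first component of $v$. Consequently, \eqref{sns} has two distinct invariant measures $\mu^\pm$, with $\mu^\pm\{v:\pm v_1(0)\ge\kappa\}\ge1-\delta$.
\end{theorem}

Thus, at a fixed small noise intensity, the equation with force $\lambda f$ has exactly one invariant measure for small $\lambda$, by Theorem \ref{th:uniq}, and more than one for $\lambda=1$.

In Sections 5.1--5.4 we construct $f$, and there we take $\eps=0$. The noise returns in Section 5.5.

\subsection{Ancient solutions}
A tempered solution on $(-\infty,t_*]$ is \emph{admissible} if there are $R$ and $y_0$ such that
\begin{equation}\label{adm}
Z_{r,y_0}(v(s))\le3\qquad\text{for }s\le t_*,\ r\in\RR,\ r\ge Ra^{(t_*-s)/2}.
\end{equation}
Bounded solutions with bounded vorticity are admissible. From now on $r_*$ satisfies \eqref{rstar} for $\vt=1,2,4$.

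\begin{lemma}\label{le:anc}
Let $v$ be admissible.
\begin{enumerate}
\item[(i)] For all $y$ and all $r\ge r_*$ in $\RR$, we have $Z_{r,y}(v(t))\le1$ at integer times and $Z_{r,y}(v(t))\le3$ at all times. In particular $|v|\le M$, where $M$ depends only on $\|f\|$.
\item[(ii)] Let $f=f_0+\Pi\dv F$, where $f_0$, $F$ and their space derivatives up to order three are bounded by $A$. Put
\[
\mathcal A=\{(t,x):t\le t_*,\ (f_0,F)(t,x)\ne0\}+[-1,0]\times D(0,1).
\]
Then $|v|\le C_A\,k*1_{\mathcal A}$, where $k(t,x)=1_{\{t>0\}}e^{-0.9t}\jb x^{-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix $y$. By \eqref{compare}, $Z_{r,y}(v(-n))\le4$ for $r\ge C_ya^{n/2}$. We apply Lemma \ref{le:step} from time $-n$ with $\vt=4$; here every $\xi_j$ equals $r_*$. Since $a^{-n}a^{n/2}\to0$, we get $Z_{r,y}\le2$ at integer times for $r\ge r_*$. We then repeat the argument with $\vt=2$ and $\vt=1$.

(ii) Let $\Phi=k*1_{\mathcal A}$. We claim that for each $\eta>0$ there is $c=c(\eta,A)>0$ such that $\Phi\ge c$ wherever $|v|>\eta$. Otherwise, after translations, we find solutions with $|v(0,0)|>\eta$ for which the supports of $(f_0,F)$ leave every compact subset of $(-\infty,0]\times\R^2$. By (i), a subsequence converges locally uniformly to a non-zero bounded ancient solution with zero force. Its vorticity is bounded, so it vanishes by the maximum principle and the damping. The limit is then constant in space and solves $v'=-v$. Being bounded, it is zero, a contradiction.

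Hence $|v|^2\le\eta|v|+C_\eta\Phi$. Also $|f_0|+|F|\le C\Phi$. Let $k_1$ be either the kernel of $S(t)$ or $|K_t|$. Splitting the space integral at $|y|=|x|/2$, we get
\[
\int k_1(t,y)\jb{x-y}^{-3}dy\le Ce^{-t}(t^{-1/2}+t^{3/2})\jb x^{-3},
\]
so that $k_1*\Phi\le C\Phi$. Duhamel's formula gives $|v|\le C_\eta\Phi+\eta|K|*|v|$. Since $v$ is bounded, we conclude by iterating this inequality with $\eta$ small.
\end{proof}

\subsection{Amplifiers}
For a divergence free $U\in C_c^\infty$, let $\LL_Uw=\Delta w-w-\Pi\dv(U\odot w)$.

\begin{lemma}\label{le:unst}
For some such $U$, the operator $\LL_U$ on $H$ has an eigenvalue with positive real part.
\end{lemma}
\begin{proof}
We use \cite[Theorem 2.1 and Proposition 2.2]{ABC}. They provide $m\ge2$ and a smooth compactly supported radial vortex $\bar U$ such that, on the $m$-fold symmetric functions in $L^2(\R^2)$, the linearized Euler operator $-\bar U\cdot\nabla+\mathsf K$ has an isolated eigenvalue $\lambda_0$ with $\re\lambda_0>0$. Here $\mathsf K\omega=-(\nabla^\perp\Delta^{-1}\omega)\cdot\nabla\curl\bar U$ is compact.

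The operators $A_\nu=\nu\Delta-\bar U\cdot\nabla$, $\nu\ge0$, generate contraction semigroups. They converge to $A_0$ on test functions, which form a core, so their resolvents converge strongly. Hence $(\lambda-A_\nu)^{-1}\mathsf K$ converges in norm, locally uniformly in $\re\lambda>0$. If $I-(\lambda-A_\nu)^{-1}\mathsf K$ were invertible on a small disc around $\lambda_0$ for a sequence $\nu\to0$, the maximum principle would bound the inverses at $\lambda_0$, which is impossible. So $A_\nu+\mathsf K$ has eigenvalues $\lambda_\nu\to\lambda_0$.

For an eigenfunction $\omega$, the function $(\lambda_\nu-\nu\Delta)\omega$ is the divergence of an $L^2$ field. Thus the corresponding velocity is in $L^2$. For $U=\bar U/\nu$ it is an eigenfunction of $\LL_U$ with eigenvalue $\lambda_\nu/\nu-1$, and it suffices to take $\nu$ small.
\end{proof}

We fix this $U$. By Duhamel's formula $e^{t\LL_U}-S(t)$ is compact. Hence $H$ is the sum of a finite dimensional invariant subspace and an invariant subspace on which the semigroup is bounded. It follows that there are $\lambda>0$ and an integer $d\ge0$ such that, with
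\[
\Gamma(t)=(1+t)^de^{\lambda t},\qquad\tilde\Gamma(t)=(1+t^{-1/2})\Gamma(t),
\]
we have $\|e^{t\LL_U}\|\le C\Gamma(t)$, and $H_0=\{w:\|e^{t\LL_U}w\|_H=o(\Gamma(t))\}$ is a closed proper subspace of $H$.

An \emph{amplifier} of duration $T\ge1$ is a smooth divergence free field $U_T(t,x)$, supported in $[0,T+1]$ times a fixed disc, which equals $U_{\rm in}(t)$ on $[0,1]$, $U$ on $[1,T]$ and $U_{\rm out}(t-T)$ on $[T,T+1]$. The fields $U_{\rm in},U_{\rm out}$ and all the constants below are independent of $T$. We put
\[
\kappa=1/\Gamma(T),\qquad\|F\|_*=\sup_x\jb x^{-1/2}|F(x)| .
\]
By \eqref{oseen}, convolution with $K_t$ has norm at most $Ct^{-1/2}e^{-t/2}$, both for $\|\cdot\|_\infty$ and for $\|\cdot\|_*$.

\begin{lemma}\label{le:lin}
{\rm(i)} If $w$ and $F$ are bounded, vanish for $t<0$ and satisfy $w'=\LL_{U_T}w-\Pi\dv F$, then
\[
\|(w+K*F)(t)\|_\infty\le C\int_0^t\tilde\Gamma(t-s)\|F(s)\|_*\,ds .
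\]
{\rm(ii)} Fix $C_2$ and $T'$, and let $\eta=\eta(T)\ge0$ satisfy $\eta T^{d+1}\to0$ as $T\to\infty$. Let $0<A\le C_2$, and let $y:[0,T+T']\to[0,C_2]$ be continuous with
\[
y(t)\le A\kappa\Gamma(t)+C_2\int_0^t\tilde\Gamma(t-s)\big(\eta+\kappa\Gamma(s)+y(s)\big)y(s)\,ds .
\]
Then $y\le CA\kappa\Gamma$ if $T$ is large.
\end{lemma}
\begin{proof}
(i) The field $w_1=w+K*F=-K*(U_T\odot w)$ takes values in $H$ and solves
\[
w_1'=\LL_{U_T}w_1+\Pi\dv\big(U_T\odot(K*F)\big).
\]
The propagator of $\LL_{U_T}$, composed with $\Pi\dv$, has norm at most $C\tilde\Gamma(t-s)$ on $L^2$. Since $U_T$ has compact support, this gives the bound in $L^2$. We pass to $L^4$ and then to $L^\infty$ by using $w_1=-K*(U_T\odot w)$ and $\|K_t\|_{L^{4/3}}\le Ce^{-t}t^{-3/4}$.

(ii) We have $\Gamma(s)\le e^{-\lambda(t-s)}\Gamma(t)$ for $s\le t$. As long as $y\le2A\kappa\Gamma$, the integral term is therefore at most $CA\kappa\Gamma(t)\,(\eta T^{d+1}+\kappa\Gamma(t))$. Thus the bound $y\le2A\kappa\Gamma$ persists until $\kappa\Gamma$ reaches a small constant, which happens at a time $T-O(1)$. On the remaining interval, of bounded length, we use $y\le C_2$ and Gronwall's lemma for a weakly singular kernel.
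\end{proof}

For an amplifier $U_T$ and a vector $E(t)$ we define the force
\[
f[U_T,E]=\partial_tU_T-\Delta U_T+U_T+\Pi\dv(U_T\otimes U_T-U_T\odot E).
\]
For $V\in\C$, the solution with force $f[U_T,\kappa e^{-t}V]$ which vanishes for $t\le0$ is $U_T+w^V$, where $w=w^V$ solves
\begin{equation}\label{model}
w'=\LL_{U_T}w-\Pi\dv(\kappa e^{-t}U_T\odot V+w\otimes w).
\end{equation}
This equation models the reaction of the amplifier to the weak uniform flow $\kappa e^{-t}V$. In view of \eqref{oseen}, the flow produced far away is governed by the complex number
\[
h_T(V)=\int_0^\infty e^{t-T}\int_{\R^2}\big((U_T+w^V)^2-U_T^2\big)\,dx\,dt .
\]

\begin{proposition}\label{pr:h}
One can choose $U_{\rm in}$, $U_{\rm out}$ and a sequence $T\to\infty$ along which $h_T$ converges locally uniformly to a bounded continuous function $h:\C\to\C$. Moreover $h(V)=IV+O(|V|^{4/3})$ near $0$, where $I$ is a non-zero real-linear map.
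\end{proposition}
\begin{proof}
Let first $U_{\rm in}$ and $U_{\rm out}$ be arbitrary. For $\kappa|V|\le1$, Lemma \ref{le:anc} gives
\begin{equation}\label{dom}
|w^V(t,x)|\le Ce^{-0.9(t-T)_+}\jb x^{-3},
\end{equation}
with $C$ independent of $V$ and $T$. Hence $|h_T(V)|\le C$. For $V,V'$ in a bounded set and $t\le T+T'$, Lemma \ref{le:lin} gives successively
\[
\|w^V(t)\|_\infty\le C|V|\kappa\Gamma(t),\qquad\|w^V(t)-w^{V'}(t)\|_\infty\le C|V-V'|\kappa\Gamma(t).
\]
With \eqref{dom} we get $|h_T(V)-h_T(V')|\le C_{T'}|V-V'|+Ce^{-0.8T'}$ for large $T$. By the Arzel\`a-Ascoli theorem, every sequence $T\to\infty$ has a subsequence along which $h_T$ converges to a bounded continuous function.

Let $u^V$ solve $u'=\LL_{U_T}u-e^{-t}(V\cdot\nabla)U_T$ with $u(0)=0$. For $|V|\le1$ and $t\le T+1$, Lemma \ref{le:lin}(i) gives $\|w^V-\kappa u^V\|_\infty\le C|V|^2$. On the same interval,
\[
\|w^V\|_{L^2}^2\le C\int\min(|V|,\jb x^{-3})^2dx\le C|V|^{4/3}.
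\]
Afterwards the force vanishes and $\|w^V\|_{L^2}^2$ decays at least like $e^{-2(t-T-1)}$. Hence, uniformly in $T$,
\[
h_T(V)=I_TV+O(|V|^{4/3}),\qquad I_TV=2\kappa\int_0^{T+1}e^{t-T}\int U_Tu^V\,dx\,dt,
\]
and the maps $I_T$ are bounded. It remains to ensure that $I_TV$ has a non-zero limit for $V=1$. We write $u$ for this $u^V$.

\emph{Choice of $U_{\rm in}$.} For $1\le t\le T$ we have $u'=\LL_Uu-e^{-t}\partial_1U$. Let $\mathcal C$ be the set of values $u(1)$ for which the solution of this equation on $[1,\infty)$ is $o(\Gamma)$. It is empty or a coset of $H_0$, hence closed. On $[0,1]$ consider the pulses $\mu\pi_0(t)\zeta(x)$ in place of $U_{\rm in}$, where $\mu\in\R$, $\pi_0\in C_c^\infty(0,1)$ and $\zeta$ is a divergence free test field. They give
\[
u(1)=-\mu\int_0^1\pi_0(s)e^{-s}S(1-s)\partial_1\zeta\,ds+O(\mu^2).
\]
Suppose that all these values lie in $\mathcal C$. Then $0\in\mathcal C$, so $\mathcal C=H_0$. Letting $\mu\to0$ and concentrating $\pi_0$ at $1$, we get $\partial_1\zeta\in H_0$ for all $\zeta$. This is impossible, because these fields are dense in $H$.

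So some pulse gives $u(1)\notin\mathcal C$. We obtain $U_{\rm in}$ by adding to it a smooth switching on of $U$ during a short interval ending at $1$. This changes $u(1)$ arbitrarily little, so still $u(1)\notin\mathcal C$. Now $\kappa u(T)$ is bounded, approaches a finite dimensional subspace and does not tend to zero. Hence, along a sequence, $\kappa u(T)\to\bar u\ne0$ in $H$, and the part of $I_T1$ coming from $t\le T$ converges to a number $I'$. Neither limit depends on $U_{\rm out}$.

\emph{Choice of $U_{\rm out}$.} The remaining part of $I_T1$ converges to $I''=2\int_0^1e^s\int U_{\rm out}(s)\bar u(s)\,dx\,ds$, where $\bar u'=\LL_{U_{\rm out}}\bar u$ and $\bar u(0)=\bar u$. Let $U_{\rm out}$ be a fast switching off of $U$ plus a pulse. As the switching time tends to $0$,
\[
I''\to2\mu\int_0^1\pi_0(s)e^s\int\zeta\,S(s)\bar u\,dx\,ds+O(\mu^2).
\]
If the complex integral $\int\zeta\bar u\,dx$ vanished for all divergence free test fields $\zeta$, the components of $\bar u$ would satisfy the Cauchy-Riemann equations, and $\bar u\in L^2$ would be zero. So for some $\zeta$, and $\pi_0$ concentrated near $0$, the limit is not constant in $\mu$. Thus we can arrange $I'+I''\ne0$.
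\end{proof}

From now on $T$ tends to infinity along this sequence.

\subsection{Networks of amplifiers}
A \emph{network} consists of layers $\mathcal N_p$ and gains $g_p>0$, $p\in\Z$. Each element $j$ of a layer has a position $X_j\in\C$, a delay $\tau_j\ge0$ and an angle $\theta_j$. These data are $8$-periodic in $p$ and $2\Z^2$-periodic in space, with a finite non-zero number of elements per period. Positions in the same layer, or in consecutive layers, are distinct. Each element also has a \emph{bias} $b_j\in\C$. The biases lie in a fixed bounded set and need not be periodic.

Put $L=\kappa^{-1/13}$, so that $T$ is of order $\log L$, and
\[
t_0=0,\qquad t_{p+1}=t_p+T+10\log L-\log g_p .
\]
For $j\in\mathcal N_p$ let $U_j(t,x)=e^{i\theta_j}U_T\big(t-t_p-\tau_j,\,e^{-i\theta_j}(x-LX_j)\big)$. For large $T$ these fields have disjoint supports. The force of the network is
\begin{equation}\label{force}
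f=\sum_p\sum_{j\in\mathcal N_p}f\big[U_j,\ \kappa e^{-(t-t_p)}b_j\big].
\end{equation}
It satisfies {\bf (F)} and the assumptions of Lemma \ref{le:anc}(ii), uniformly in $T$. Given a solution $v$, the \emph{input} and \emph{output} of $j\in\mathcal N_p$ are
\[
V_j=\kappa^{-1}v(t_p,LX_j),\qquad q_j=e^{\tau_j+2i\theta_j}\,h\big(e^{-\tau_j-i\theta_j}(V_j+b_j)\big).
\]

\begin{proposition}\label{pr:net}
As $T\to\infty$,
\[
V_j=\frac{g_p}\pi\sum_{k\in\mathcal N_p}\overline{q_k/(X_j-X_k)^3}+o(1),\qquad j\in\mathcal N_{p+1},
\]
uniformly in $p$, $j$, the biases and the admissible solution $v$ on $(-\infty,t_{p+1}]$.
\end{proposition}
\begin{proof}
We shift time so that $t_p=0$. Let $\varrho(x)$ be the distance from $x$ to $\{LX_k:k\in\mathcal N_p\}$. The preceding layers are switched off by time $-10\log L+O(1)$. Lemma \ref{le:anc}(ii), with $t_*=0$ and with $t_*=t_{p+1}$, gives
\begin{equation}\label{apriori}
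\|v(0)\|_\infty\le CL^{-9},\qquad|v(t,x)|\le Ce^{-0.9(t-T)_+}\jb{\varrho(x)}^{-3}+CL^{-9}
\end{equation}
for $0\le t\le t_{p+1}$.

\emph{Step 1: the far field.} Duhamel's formula for $v-\sum_kU_k$ gives
\[
v(t_{p+1})=S(t_{p+1})v(0)-\int_0^{t_{p+1}}K_{t_{p+1}-s}*F(s)\,ds,
\]
where $F=v\otimes v-\sum_kU_k\otimes U_k+\kappa e^{-s}\sum_kU_k\odot b_k$. By \eqref{apriori},
\[
e^{-(t_{p+1}-s)}|F(s,y)|\le CL^{-10}e^{-0.8|s-T|}\jb{\varrho(y)}^{-6}+CL^{-18}e^{-(t_{p+1}-s)}.
\]
Let $|x-LX_j|\le\sqrt L$. The term $S(t_{p+1})v(0)$ is $O(L^{-19})$. The region $\varrho(y)>\sqrt L$ contributes $O(L^{-15})$. Indeed, $\varrho(y)\ge cL$ when $|x-y|\le cL$; elsewhere $|K_t|\le Ce^{-t}|x-y|^{-3}$, and $\int_{|y|>\sqrt L}|y|^{-6}dy\le CL^{-2}$.

On the discs $D(LX_k,\sqrt L)$ we use the expansion in \eqref{oseen} and replace $x-y$ by $L(X_j-X_k)$. The relative error is $O(L^{-1/2})$, and the biases contribute $O(\kappa^2)$. Since $e^{-(t_{p+1}-s)}=g_pL^{-10}e^{s-T}$ and $\kappa=L^{-13}$, we obtain
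\begin{equation}\label{far}
\kappa^{-1}v(t_{p+1},x)=\frac{g_p}\pi\sum_k\overline{Q_k/(X_j-X_k)^3}+O(L^{-1/2}),
\end{equation}
where
\[
Q_k=\int_0^{t_{p+1}}e^{s-T}\int_{D(LX_k,\sqrt L)}(v^2-U_k^2)\,dy\,ds,\qquad|Q_k|\le C .
\]

\emph{Step 2: the amplification.} Formula \eqref{far} for the preceding layer shows that $|V_k|\le C$ and that $v(0)=\kappa(V_k+O(L^{-1/2}))$ on $D(LX_k,\sqrt L)$. Let $\hat v(t)=S(t)v(0)$. Then $\|\hat v(t)\|_\infty\le CL^{-9}e^{-t}$. By the Gaussian decay of the heat kernel and $T=O(\log L)$,
\[
\hat v(t)=\kappa e^{-t}\big(V_k+O(L^{-1/2})\big)\quad\text{on the support of }U_k .
\]
The field $w=v-\sum_lU_l-\hat v$ is bounded and vanishes at $t=0$. For each $k$ it solves $w'=\LL_{U_k}w-\Pi\dv(F'+F'')$, where
\[
F'=\sum_{l\ne k}U_l\odot(w+\hat v+\kappa e^{-t}b_l),\qquad
F''=U_k\odot(\hat v+\kappa e^{-t}b_k)+(w+\hat v)\otimes(w+\hat v).
\]
Let $y(t)=\|w(t)\|_\infty$, and centre the norm $\|\cdot\|_*$ at $LX_k$. Then
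\[
\|F'\|_\infty+L^{1/2}\|F'\|_*\le C(y+\kappa e^{-t}),\qquad\|F''\|_\infty\le C\kappa e^{-t}+C(L^{-9}+y)y .
\]
At a point $x$ with $|x-LX_k|=\varrho(x)$ we also have $|K_t*F'|\le Ce^{-t}L^{-1}\|F'\|_\infty$. We apply Lemma \ref{le:lin}(i) at these points and take the supremum over $k$. Lemma \ref{le:lin}(ii), with $\eta=L^{-1/2}$, then gives $y\le C\kappa\Gamma$ on $[0,T+T']$ for each fixed $T'$.

Let $w_k$ be the solution of \eqref{model} with $V=e^{-\tau_k-i\theta_k}(V_k+b_k)$, delayed, rotated and translated in the same way as $U_k$. The difference $w-w_k$ solves the linear equation with operator $\LL_{U_k}$ and stress
\[
F'+U_k\odot(\hat v-\kappa e^{-t}V_k)+(w+\hat v)\otimes(w+\hat v)-w_k\otimes w_k .
\]
The norm $\|\cdot\|_*$ of this stress is at most $C\kappa\Gamma\,(L^{-1/2}+\|w-w_k\|_*)$. By Lemma \ref{le:lin},
\[
\|w-w_k\|_*\le CL^{-1/2}T^{d+1}\kappa\Gamma\qquad\text{on }[0,T+T'].
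\]
Hence $v-U_k-w_k\to0$ uniformly within any fixed distance of $(T,LX_k)$. Outside such a region, the contributions to $Q_k$ and $h_T$ are uniformly small by \eqref{apriori} and \eqref{dom}. Therefore $Q_k=e^{\tau_k+2i\theta_k}h_T(V)+o(1)=q_k+o(1)$, and \eqref{far} completes the proof.
\end{proof}

\subsection{A cellular automaton}
Let $e_m=1$ for even $m$ and $e_m=i$ for odd $m$. Put $\Lambda_0=\Z^2$ and $\Lambda_{m+1}=\Lambda_m+e_m/2$; these lattices are $4$-periodic in $m\in\Z$. A \emph{site} is a pair $z=(m,X)$ with $X\in\Lambda_m$. Its \emph{stage} is $m$, its \emph{parents} are $z^\pm=(m-1,X\pm e_{m-1}/2)$, and its \emph{location} is the space-time point $(t_{2m},LX)$.

Choose signs $\varsigma(m,X)=\pm1$, $4$-periodic in $m$ and $2\Z^2$-periodic in $X$, such that $\varsigma(m,X+e_m)=-\varsigma(m,X)$ and $\varsigma((0,0)^-)=1$. Given a solution $v$ and a sequence $\beta\in[-5,5]^\Z$, we define for $z=(m,X)$
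\[
s(z)=\varsigma(z^-)\,\kappa^{-1}v_1(t_{2m},LX),\qquad\sigma(z)=\Psi\big(s(z)+\beta_m\big),
\]
where $\Psi(s)=\max(-1,\min(1,100s))$.

\begin{proposition}\label{pr:ca}
There are a network, periodic biases for its odd layers, and a value of $T$ with the following properties. The positions in $\mathcal N_{2m}$ are the points of $\Lambda_m$. For $\beta\in[-5,5]^\Z$, give the element at $z=(m,X)$ the bias $\varsigma(z^-)\beta_m$, and let $f^\beta$ be the force \eqref{force}. Then every admissible solution with force $f^\beta$ satisfies
\begin{equation}\label{rule}
|s(z)-\sigma(z^-)-\sigma(z^+)|\le0.95
\end{equation}
at every site whose location lies in its time interval.
\end{proposition}
\begin{proof}
We begin with the estimate
\begin{equation}\label{lattice}
\frac18\sum_{X\in\frac12+\Z^2,\ X\ne\pm\frac12}|X|^{-3}\le\frac18\Big(0.83+\frac{2\pi^2}3\Big)<0.93 .
\end{equation}
The real axis contributes $2\sum_{k\ge1}(k+\frac12)^{-3}<0.83$ to the sum. For $l\ne0$, the function $x\mapsto(x^2+l^2)^{-3/2}$ is a mixture of centred Gaussians, so its Fourier transform is positive and decreasing on $[0,\infty)$. Poisson's formula turns its sum over $\frac12+\Z$ into an alternating series. That sum is therefore at most the integral $2/l^2$, and \eqref{lattice} follows.

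Fix a small $\eta>0$. We construct the network in three steps.

\emph{Even layers.} Since $I\ne0$, there are an angle $\theta$ and a real-linear functional $l$ on $\C$ such that $l(e^{2i\theta}I(e^{-i\theta}V))=\re V$. We give all the elements of the even layers this angle and a common delay $\tau$. By Proposition \ref{pr:h}, if $\tau$ is large their outputs satisfy
\begin{equation}\label{read}
|l(q)-\re(V+b)|\le\eta\qquad\text{whenever }|V+b|\le8 .
\end{equation}
Whatever the input is, the output lies in the disc $\mathbb D=\{|q|\le e^\tau\|h\|_\infty\}$.

\emph{Approximation.} The complex span of the functions $q\mapsto h(\alpha\bar q+\alpha')$, with $\alpha\in\C\setminus\{0\}$ and $\alpha'\in\C$, is dense in $C(\mathbb D)$. Indeed, let $\tilde h$ be a non-constant mollification of $h$. The closed span contains $\tilde h(\alpha\bar q+\alpha')$, and hence the derivatives of this function in $(\alpha,\bar\alpha)$ at $\alpha=0$, namely $\bar q^jq^k\,\partial^j\bar\partial^k\tilde h(\alpha')$. If $\partial^j\bar\partial^k\tilde h$ vanished identically, the Fourier transform of $\tilde h$ would be supported at the origin, and the bounded function $\tilde h$ would be constant. So the closed span contains all polynomials in $q,\bar q$, and the Stone-Weierstrass theorem applies.

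For each site $z=(m,X)$ we can thus choose a finite sum such that
\begin{equation}\label{approx}
\Big|\sum_jc_j\,h(\alpha_j\bar q+\alpha_j')-\tfrac18e_m^3\,\varsigma(z)\,\Psi\big(\varsigma(z^-)l(q)\big)\Big|\le\eta,\qquad q\in\mathbb D,
\end{equation}
with $c_j,\alpha_j\ne0$. Only finitely many different sums are needed, and we choose them periodically in $z$.

\emph{Odd layers.} Take $A>0$ with $A|c_j|\ge1$ for all $j$. To each term of \eqref{approx} we associate an element of $\mathcal N_{2m+1}$ with position $X+\epsilon y_j$, where $\epsilon>0$ is small and
\[
e^{\tau_j+2i\theta_j}=Ac_j,\qquad e^{-\tau_j-i\theta_j}\,\overline{y_j^{-3}}=\alpha_j,\qquad e^{-\tau_j-i\theta_j}b_j=\alpha_j' .
\]
Perturbing the $\alpha_j$ beforehand, we may assume that the $y_j$ of each sum are distinct. We set $g_{2m}=\pi\epsilon^3$ and $g_{2m+1}=\pi/A$.

Let $V_z$ and $q_z$ be the input and output of the element at a site $z$. By Proposition \ref{pr:net}, the input of the element $j$ attached to $z$ is $\overline{q_z/y_j^3}+O(\epsilon^3)+o(1)$. Its output is therefore close to $Ac_jh(\alpha_j\bar q_z+\alpha_j')$. Put $\tilde\sigma(z)=\Psi(\varsigma(z^-)l(q_z))\in[-1,1]$. We take first $\epsilon$ small and then $T$ large. A second application of Proposition \ref{pr:net} gives, for $z=(m+1,X)$,
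\[
\Big|V_z-\frac18\sum_{Y\in\Lambda_m}\varsigma(m,Y)\,\tilde\sigma(m,Y)\,\overline{e_m^3/(X-Y)^3}\Big|\le C\eta,
\]
where $C$ is an absolute constant. The two parents contribute $\varsigma(z^-)(\tilde\sigma(z^-)+\tilde\sigma(z^+))$, and by \eqref{lattice} the other terms contribute at most $0.93$. In particular $|V_z|\le3$ at every site. So \eqref{read} applies and gives $|\tilde\sigma-\sigma|\le100\eta$. For small $\eta$ we obtain \eqref{rule}.
\end{proof}

The network, $T$, $L$ and $\kappa$ are now fixed. The force in Theorem \ref{th:main} is
\[
f=f^{\beta},\qquad\beta_m=(-1)^m .
\]
It has period $\mathsf T=t_8$ in time and $2L$ in each space variable.

To define the initial data, let $\beta_m^\pm=\pm5$ for $m<0$ and $\beta_m^\pm=(-1)^m$ for $m\ge0$. Then $f^{\beta^\pm}=f$ for $t\ge0$. By Lemma \ref{le:step}, the solutions with force $f^{\beta^\pm}$ which start from zero at time $-n$ satisfy $Z_{r,y}\le3$ for all $y$ and all $r\ge r_*$ in $\RR$. A subsequence converges to an admissible solution $v^\pm$ on $(-\infty,0]$, and we put $v_0^\pm=v^\pm(0)\in\X$. By \eqref{rule} we have $|s|\le3$, so
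\begin{equation}\label{start}
\sigma(z)=\pm1\quad\text{for }v^\pm,\text{ at all sites of negative stage.}
\end{equation}

\subsection{Sparseness of faults}
We now switch on the noise at time $0$, setting $W=0$ for negative times. Let $v$ be one of $v^\pm$, continued for $t\ge0$ as the solution of \eqref{sns}. A site $z$ is a \emph{fault} if
\[
|s(z)-\sigma(z^-)-\sigma(z^+)|>0.96 .
\]
There are no faults of stage $m\le0$. The distance between two sites is $|z-z'|=\max(|m-m'|,|X-X'|_\infty)$. A finite set $\Sigma$ of sites is \emph{sparse} if
\[
\sum_{z\in\Sigma}(1+|z-z'|)^{-1/2}\le2\qquad\text{for every }z'\in\Sigma .
\]

\begin{proposition}\label{pr:sparse}
For every $\mathsf p>0$ there is $\eps_1>0$ such that, for $\eps\le\eps_1$ and every sparse set $\Sigma$,
\[
\PP(\text{every site of }\Sigma\text{ is a fault})\le\mathsf p^{|\Sigma|}.
\]
\end{proposition}
\begin{proof}
We use Lemma \ref{le:step} with $\vt=1$ and $R_0(y)=r_*$, where $r_*$ is enlarged so that \eqref{rstar} holds for all $\eps\le1$. This is allowed by Lemma \ref{le:anc}(i). Let $z$ be a site of positive stage with location $(t,y)$, $t\in(n,n+1]$. For $R\ge r_*$ and $N\ge1$ we say that
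\begin{itemize}
\item $z$ is \emph{$R$-irregular} if $\xi_k(y)>Ra^{(n-k)/2}$ for some $0\le k\le n$;
\item $z$ is \emph{$N$-noisy} if $\eps|W(s,x)-W(t,x)|>1/N$ for some $s\in[t-N,t]$ and $x\in D(y,N)$.
\end{itemize}

\emph{Step 1: for each $R$ there is $N$, independent of $\eps$, such that every fault is $R$-irregular or $N$-noisy.} If $z$ is not $R$-irregular, then \eqref{Rn} gives $R_{j+1}(y)\le Ra^{(n-j)/2}$ for $0\le j\le n$. By \eqref{step} and Lemma \ref{le:anc}(i), condition \eqref{adm} holds with $t_*=t$, $y_0=y$ and $aR$ in place of $R$.

Suppose that for every $N$ there is a path with a fault which satisfies this condition and is not $N$-noisy. Translating by periods of the network and passing to a subsequence, we may assume that the site is always the same and that the shifted sequences $\beta$ converge termwise. By \eqref{adm} and Lemma \ref{le:point}, the velocities are bounded in $W^{1,4}_{\rm loc}$, locally uniformly in time. The increments of the noise tend to zero locally uniformly, so the equation gives equicontinuity in time. Hence a subsequence converges locally uniformly on $(-\infty,t]\times\R^2$. The nonlinear term passes to the limit, because \eqref{adm} makes $\jb x^{-3}|v|^2$ uniformly integrable at infinity. The limit is an admissible solution with some force $f^\beta$, and it violates \eqref{rule}. This contradicts Proposition \ref{pr:ca}.

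\emph{Step 2: irregular sites.} If $z$ is $R$-irregular, there are $k\le n$, a radius $r\in\RR$ with $r>Ra^{(n-k)/2-1}$, and a sign such that $\pm M_{k,r,y}$ reaches $1/40$. Fix such a triple $(k_z,r_z,\pm)$ for each $z$ in a sparse set $\Sigma$. Let $M_z$ be the corresponding signed martingale, stopped when it reaches $1/40$ and constant outside $[k_z,k_z+1]$. Put $M=\sum_zr_z^{1/4}M_z$. By \eqref{qv}, \eqref{cube} and the Cauchy-Schwarz inequality,
\[
\frac{d\jb M}{ds}\le C\,\sup_\square\Big(\sum_{z\text{ active}}r_z^{1/2}\varphi_{z,\square}^{1/2}\Big)\ \#\{z\text{ active}\},
\]
where $z$ is active if $s\in(k_z,k_z+1)$, and $\varphi_z$ is its weight. For an active site with location $(t,y)$ we have $r_z\ge c(1+|t-s|)$. Hence
\[
r_z^{1/2}\varphi_z(s,x)^{1/2}\le\rho_{r_z}(x-y)^{-3/4}\le C(1+|t-s|+|x-y|)^{-1/2}.
\]
Comparing with the site of $\Sigma$ whose location is closest to $(s,x)$, and using sparseness, we see that the supremum is bounded by a constant. Thus $\jb M_\infty\le C|\Sigma|$ and $\EE\,e^{M_\infty}\le e^{C|\Sigma|}$. The probability that all the $M_z$ reach $1/40$ is therefore at most $\prod_zCe^{-r_z^{1/4}/40}$. For each $r$ there are $O(1+\log r)$ possible values of $k$. Summing over the triples, we get
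\[
\PP(\text{every site of }\Sigma\text{ is $R$-irregular})\le\Big(C\sum_{r\in\RR,\ r>R/a}(1+\log r)\,e^{-r^{1/4}/40}\Big)^{|\Sigma|}.
\]

\emph{Step 3: conclusion.} Let $\mathsf p_0\in(0,1)$. Choose $R$ so that the last bracket is at most $\mathsf p_0$, and then $N$ as in Step 1. The probability that a site is $N$-noisy tends to zero with $\eps$, uniformly in the site. These events have a finite range of dependence, because $\chi$ has compact support. So, for small $\eps$, all the sites of a finite set $\Sigma$ are $N$-noisy with probability at most $\mathsf p_0^{|\Sigma|}$.

If every site of a sparse set $\Sigma$ is a fault, then at least half of them are irregular or at least half are noisy. Subsets of sparse sets are sparse, so this has probability at most $2^{|\Sigma|+1}\mathsf p_0^{|\Sigma|/2}$. It remains to take $\mathsf p_0$ small.
\end{proof}

\subsection{Existence of two invariant measures}
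At a site of stage $m\ge0$ which is not a fault, the definitions of $\Psi$ and $\beta$ give the following rules.
\begin{itemize}
\item If $m$ is odd, the parents are horizontal neighbours. Then $\sigma=1$ if both parents have $\sigma=1$, and $\sigma=-1$ if one of them has $\sigma=-1$.
\item If $m$ is even, the parents are vertical neighbours. Then $\sigma=1$ if one parent has $\sigma=1$, and $\sigma=-1$ if both have $\sigma=-1$.
\end{itemize}
For $v^+$, let $E=\{z:\sigma(z)\ne1\}$, and call the second coordinate of $X$ the \emph{height} of the site $(m,X)$. For $v^-$, let $E=\{z:\sigma(z)\ne-1\}$, and let the height be the first coordinate. By \eqref{start}, $E$ has no site of negative stage. In both cases, a site of $E$ which is not a fault has a parent in $E$, and both its parents are in $E$ if their heights differ.

Let $d_0=2$ and $d_{k+1}=10^{k+6}d_k$. Let $\FF_0$ be the set of faults, and
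\[
\FF_{k+1}=\{z\in\FF_k:\ 30d_k\le|z-z'|\le6d_{k+1}\text{ for some }z'\in\FF_k\}.
\]

\begin{lemma}\label{le:toom}
If $z\in E$, then $\dist(z,\FF_k)\le1000d_k$ for some $k$.
\end{lemma}
\begin{proof}
Call $z$ \emph{$k$-clear} if $\dist(z,\FF_j)>1000d_j$ for all $j<k$. Put $u_0=1/4$ and $u_{k+1}=u_k-4200d_k/d_{k+1}$, so that $u_k\ge1/8$. We prove the following statement by induction on $k$.

\smallskip
\emph{Let $z\in E$ be $k$-clear with $\dist(z,\FF_k)>3d_k$, and choose a direction, up or down. Then there is a $k$-clear $z'\in E$, earlier by $n\in[d_k,2d_k]$ stages, such that $|z-z'|=n$ and the height has moved by at least $u_kn$ in the chosen direction.}
\smallskip

We call this a \emph{$k$-move} of length $n$. A $0$-move is obtained by passing to a parent twice, which changes the height by $1/2$.

Let $z$ satisfy the assumptions at level $k+1$, and let $\mathcal C$ be the set of sites of $\FF_k$ within distance $3d_{k+1}$ of $z$. None of them is in $\FF_{k+1}$, so $\mathcal C$ has diameter less than $30d_k$. We shall make $k$-moves of total length at most $2d_{k+1}$, so the rest of $\FF_k$ will stay at distance greater than $1000d_k$.

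We move in the chosen direction as long as the distance to $\mathcal C$ exceeds $1000d_k$. Suppose that we arrive at a site $z_1$ where this fails; then $\dist(z_1,\mathcal C)>998d_k$. We pick a site of $\mathcal C$ and make a detour of $2100$ moves, in the direction which leads away from its height. After a length $n$ of the detour, the distance to $\mathcal C$ is at least
\[
\max\big(998d_k-n,\ n/8-30d_k\big)>3d_k ,
\]
so all these moves are possible. After the detour we are more than $1000d_k$ stages earlier than every site of $\mathcal C$. We then resume the chosen direction, and no second detour is needed.

We stop at the first site, with no detour due or in progress, at which the total length $n$ is at least $d_{k+1}$. This site is $(k+1)$-clear, and $n\le d_{k+1}+4202d_k\le2d_{k+1}$. The height has moved by at least $u_kn-4200d_k\ge u_{k+1}n$ in the chosen direction. This completes the induction.

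If the lemma were false for $z$, a $k$-move from $z$ would exist for every $k$. Then $E$ would contain sites of negative stage, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\mathcal T_0(z)=\{\{z\}\}$. Let $\mathcal T_{k+1}(z)$ consist of the sets $\Sigma\cup\Sigma'$ with $\Sigma\in\mathcal T_k(z)$, $\Sigma'\in\mathcal T_k(z')$ and $30d_k\le|z-z'|\le6d_{k+1}$. If $z\in\FF_k$, some set in $\mathcal T_k(z)$ consists of faults.

By induction, each set in $\mathcal T_k(z)$ lies within distance $7d_k$ of $z$. Hence the two halves of a set in $\mathcal T_{k+1}(z)$ are at distance at least $16d_k$. It follows that each set in $\mathcal T_k(z)$ has $2^k$ elements. It is also sparse, because $\sum_j2^j(16d_j)^{-1/2}\le1$. Moreover $\#\mathcal T_k(z)\le n_k$, where $n_0=1$ and $n_{k+1}=Cd_{k+1}^3n_k^2$. Since $\sum_k2^{-k}\log d_k<\infty$, we have $n_k\le C^{2^k}$.

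Proposition \ref{pr:sparse} and Lemma \ref{le:toom} now give, for every site $z$,
\[
\PP(z\in E)\le\sum_{k\ge0}Cd_k^3\,(C\mathsf p)^{2^k}.
\]
Choose $\mathsf p\le\delta/3$ so small that the right hand side is at most $\delta/3$, and take the corresponding $\eps_1$.

For $k\ge1$ consider the site $z=(4k,0)$, whose location is $(k\mathsf T,0)$. With probability at least $1-\delta$, it is not a fault and neither of its parents is in $E$. In that case $\pm s(z)\ge2-0.96>1$, that is, $\pm v_1^\pm(k\mathsf T,0)\ge\kappa$. This is the first claim.

By Theorem \ref{th:exist}, the averages of the laws of $v^\pm(k\mathsf T)$ have limit points $\mu^\pm$, which are invariant measures. The sets $\{v:\pm v_1(0)\ge\kappa\}$ are closed, so each has mass at least $1-\delta>1/2$ under the corresponding measure. Since they are disjoint, $\mu^+\ne\mu^-$.
\end{proof}

\end{document}
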